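# The genus of smooth curves in projective space

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $r\ge 6$ we determine all the pairs $(d,g)$ for which $\mathbb P^r$ contains a smooth, irreducible, nondegenerate curve of degree $d$ and genus $g$. Together with the known cases $r\le5$, this solves the Halphen–Castelnuovo problem. Every genus up to an explicit number, roughly $3d^2/8r$, occurs. Above it the genera that occur are those of an explicit list of curves on scrolls and on del Pezzo surfaces.

## INTRODUCTION.

This paper answers the following question. *For which triples $(d,g,r)$ is there a smooth, irreducible, nondegenerate curve of degree $d$ and genus $g$ in $\mathbb P^r$?*

Castelnuovo found the largest genus, but there are gaps below it. The question was answered for $r=3$ in [G-P], for $r=4,5$ in [Ra], and for $r=6$ in [Ci]. For arbitrary $r$, ranges without gaps were obtained in [C-S], [Ci] and [Pa]. The last paper reaches about $3d^2/8r$ and conjectures that the remaining region is the right lacunary domain. That region is tied to the Eisenbud–Harris conjecture, by which curves of large genus lie on surfaces of small degree. The conjecture is proved in [E-H] for $d$ exponentially large in $r$, and its first cases are proved in [E-H] and [Pk]. The starting point of the present work is [dC], which bounds the genera of curves on the three dimensional quadric by a systematic use of the Uniform Position Principle.

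Theorem 1.4 gives the answer with no assumption on the degree. The main step is to show that a curve in the lacunary region lies on a surface of degree less than $4(r-1)/3$. We do this by proving that the points of a general hyperplane section are not isolated in the intersection of the quadrics containing them. The syzygies needed come from a linear form of Petridis' proof of the Plünnecke inequality ([Pt]; see also [L]).

The paper is organized as follows. §1 contains the statement and some preparatory material. §2 studies the quadrics through a hyperplane section, and §3 produces the surface. §4 classifies the curves on it and proves the existence statements. The absence of gaps, Proposition 4.4, is in substance the theorem of [Pa] and uses the same kind of surfaces; we give a short proof because we need the exact threshold. §5 raises two questions.

## 1. PRELIMINARIES.

We work over $\mathbb C$. Numerical equivalence is denoted by $\equiv$.

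**(1.1)** *Throughout, $d\ge r\ge 6$ and $g\ge0$ are integers, and*
$$n:=r-1,\qquad \alpha:=\lceil n/3\rceil,\qquad s_0:=n+\alpha=\lceil 4n/3\rceil .$$
In (1.5), (1.7) and §2 the integer $n$ is allowed to be smaller.

**(1.2) Definition.** For $s\ge n$ and $m\ge1$ put
$$G_{2m+1}(d,r,s):=m(d-r)-s\binom m2,\qquad G_{2m+2}(d,r,s):=G_{2m+1}(d,r,s)+\Big\lfloor\frac{d-(m-1)s}2\Big\rfloor-n,$$
$$\pi(d,r,s):=\max_{a\ge3}G_a(d,r,s),\qquad \pi(d,r):=\pi(d,r,s_0).$$

These functions are nonincreasing in $r$ and in $s$. If
$$\Phi_a(d,r,s):=(a-1)d+(s-r)a-sa^2/4,$$
then
$$G_a=\lfloor \Phi_a/2\rfloor+1\quad(a\text{ even}),\qquad \Phi_a=2G_a-2+\tfrac14(3s-4r+8)\quad(a\text{ odd}).\tag{1.2.1}$$

**(1.3) Definition.** The pair $(d,g)$ is in the class $\mathfrak S(r)$ if there are integers $q\ge0$, $m\ge2$ and $s$, with $n+q\le s<4n/3$, such that
$$g=mq+(m-1)(d-1)-s\binom m2,\tag{1.3.1}$$
$$d\ge me,\qquad\text{and}\quad d\le me+1\ \text{ if } e=s .$$
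Here $i:=n+2q-s$, and $e:=n+i$ if $i>0$, while $e:=\lceil s/2\rceil$ if $i\le0$.

The pair $(d,g)$ is in the class $\mathfrak D(r)$ if on some smooth del Pezzo surface with $K^2\ge5$ there are an ample class $H$ and a nef class $C$ with
$$\tfrac12H\cdot(H-K)\ge r,\qquad H^2<\min(d,4n/3),\qquad C\cdot H=d,\qquad C\cdot(C+K)=2g-2 .$$

Both conditions are finite numerical checks. The second takes place in the Picard lattice of $\mathbb P^1\times\mathbb P^1$ or of the plane blown up at no more than four general points.

**(1.4) Theorem.** *Notation as above. There is a smooth, irreducible, nondegenerate curve of degree $d$ and genus $g$ in $\mathbb P^r$ if and only if*
$$g\le\pi(d,r)\qquad\text{or}\qquad (d,g)\in\mathfrak S(r)\cup\mathfrak D(r).$$

**(1.5)** We recall some facts from [E-H] and [A-C-G-H], Ch. III. Let $\Gamma\subset\mathbb P^n$ be a general hyperplane section of an integral nondegenerate curve of degree $d$ and genus $g$. The monodromy is the full symmetric group. Hence an algebraic property of one ordered subset of $\Gamma$ holds for all ordered subsets of that size. We say that $\Gamma$ is in *symmetric position*. The Veronese images of $\Gamma$ are then in symmetric position in their spans.

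Let $h$ be the Hilbert function of $\Gamma$, and put
$$b_t:=d-h(t),\qquad \gamma_t:=h(t)-h(t-1)-n .$$
A form of degree $t$ vanishing at $h(t)$ points of $\Gamma$ vanishes on $\Gamma$. Moreover
$$g\le\sum_{t\ge1}b_t,\qquad h(t+u)\ge\min\big(d,\,h(t)+h(u)-1\big).\tag{1.5.1}$$
An integral nondegenerate curve $Z\subset\mathbb P^n$ satisfies
$$h_Z(t)-h_Z(t-1)\ge\min(\deg Z,\,2n-1),\qquad t\ge2.\tag{1.5.2}$$

The proof of the next lemma is Petridis' argument.

**(1.6) Lemma.** *Let $M$ be a finitely generated graded module over $R=\mathbb C[v_1,\dots,v_k]$, and let $F\in R_2$. Then the rank of $F:M_0\to M_2$ is at most $\dim M_1$.*

*Proof.* It suffices to show that $F$ is not injective on any subspace of $M_0$ of dimension greater than $\dim M_1$. Inside such a subspace choose $U$ minimal with $\dim R_1U<\dim U$. For every $Y\subseteq U$ one has
$$\dim R_1U-\dim R_1Y\le\dim U-\dim Y .$$
Put $Y_j:=\{u\in U: v_ju\in\sum_{i<j}v_iU\}$. Then $v_jR_1Y_j\subseteq\sum_{i<j}v_iR_1U$, whence
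$$\dim R_2U\le\sum_j(\dim R_1U-\dim R_1Y_j)\le\sum_j(\dim U-\dim Y_j)=\dim R_1U<\dim U .$$
So $F$ is not injective on $U$. Q.E.D.

The following is classical adjunction theory (cf. [Ho]).

**(1.7) Lemma.** *Let $X\subset\mathbb P^{n+1}$ be an integral nondegenerate surface of degree $s<2n$. Let $S$ be its minimal desingularization, $H$ the hyperplane class, $p$ the genus of a general member of $|H|$, and $q:=h^1(\mathcal O_S)$. Assume $h^0(H)=n+2$.*

*Then $q\le p\le s-n$, no curve of degree greater than $s-n$ lies in $\operatorname{Sing}X$, and one of the following holds.*

*(i) $(S,H)$ is a scroll $\mathbb P(E)$ over a curve of genus $q$, and $i:=h^1(H)=n+2q-s$. A curve of degree $d$ meeting the fibres $m$ times has arithmetic genus (1.3.1). If $i>0$, there is a section $\sigma$ with $H\cdot\sigma\le2(q-i)$, and $d\ge m(n+i)$ for every other integral curve.*

*(ii) $S$ is rational, $p=s-n$, $h^1(H)=0$ and $K^2\ge4n+4-3s$.*

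*(iii) $q>0$ and $s\le4p-4$, so that $s\ge4(n+1)/3$. If moreover $p<s-n$ and $s\le(3n+3)/2$, then $K+H\equiv(p-1)f$, where $f$ is a ruling with $H\cdot f=2$.*

*Proof.* By Castelnuovo's bound, a general hyperplane section of $X$ has arithmetic genus at most $s-n$. This gives the first assertions. It also gives $K\cdot H=2p-2-s<0$, so $S$ is birationally ruled. If $q=0$, restriction to a member of $|H|$ gives $p=s-n$ and $h^1(H)=0$.

No $(-1)$-curve is orthogonal to $H$. By the cone theorem, either $(S,H)$ is a scroll, or it is the Veronese surface (which satisfies (ii)), or $N:=K+H$ is nef.

Suppose that $N$ is nef. Then $0\le N^2=K^2+4p-4-s$. This gives (ii) if $q=0$. If $q>0$, then $K^2\le8-8q$ and $s\le4p-4$. If in addition $N^2>0$, the nonnegativity of the $\Delta$-genus [F] gives $N^2\ge h^0(N)-2=p-q-2$, hence $s\le3p-1$. When $p<s-n$ this forces $2s\ge3n+4$. If $N^2=0$, the base point free theorem gives the conic fibration.

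Suppose that $S=\mathbb P(E)$ over a curve $Y$, and that $i=h^0(E^\vee\otimes K_Y)>0$. The sheaf $E$ does not embed in $K_Y^{\oplus2}$: otherwise Clifford's theorem would give $h^0(E)\le\max(q,\,s/2+2)<n+2$. So all the maps $E\to K_Y$ factor through one quotient line bundle $L$, and $h^0(K_Y-L)\ge i$. By Clifford's theorem $\deg L\le2(q-i)$. Let $\sigma$ be the corresponding section. For any other integral curve $C$ one has $0\le C\cdot\sigma=d-m(s-\deg L)$. The genus formula is adjunction. Q.E.D.

## 2. THE QUADRICS THROUGH A HYPERPLANE SECTION.

In this section $\Gamma\subset\mathbb P^n$ is a nondegenerate set of $d\ge2n+1$ points in symmetric position. Write $\gamma:=\gamma_2$ and $b:=b_2$. Let $I_2$ be the space of quadrics through $\Gamma$, and let $I$ be the ideal it generates.

After choosing coordinate vectors for the points, forms become functions on $\Gamma$. Let $V$ and $G=V^2$ be the spaces of linear and of quadratic functions. For a space $U$ of functions, $U(-\Sigma)$ is the subspace vanishing on $\Sigma$, and $U^\perp$ is taken with respect to the standard pairing on $\mathbb C^\Gamma$.

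**(2.1)** The following quadrics of rank at most four go back to Fano (cf. [E-H], [Pk]).

Choose $z_1,\dots,z_{n+1}\in\Gamma$, with dual basis $v_1,\dots,v_{n-1},x,y$ of $V$. Put $\Sigma:=\{z_1,\dots,z_{n-1}\}$ and $P:=V(-\Sigma)=\langle x,y\rangle$.

A *relation* of $P$ is a pair $(w,w')$ of linear forms with $yw-xw'\in I_2$. It satisfies $w(z_{n+1})=0$. If also $w|_\Sigma=0$, the pair is a multiple of $(x,y)$. Let $\nu$ be the dimension of the space of the restrictions $w|_\Sigma$. By symmetry, *their values at any $\nu$ points of $\Sigma$ can be prescribed arbitrarily.*

Let $c$ be the codimension of $PV$ in the $(n+2+\gamma)$-dimensional space $G(-\Sigma)$. Since $\nu+1=2(n+1)-\dim PV$,
$$\nu-c=n-\gamma-1.\tag{2.1.1}$$

Write $\Sigma=\Sigma_1\sqcup\Sigma_2$ with $|\Sigma_2|=\nu$, and put $R:=\mathbb C[v_j:z_j\in\Sigma_1]$. If $\nu\ge1$, fix
$$Q=yw_0-xw_0'\in I_2,\qquad w_0\text{ nowhere zero on }\Sigma .$$

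Let $z_i\in\Sigma_2$ and $z_j\in\Sigma$, with $j\neq i$. Put $T_{ij}:=\Sigma_2\setminus\{z_i\}$, with $z_j$ replaced by $z_{n+1}$ if it occurs. These are $\nu-1$ base points of the pencil $\langle x,v_j\rangle$. By symmetry that pencil has a relation
$$Q_{ij}=v_jw-xw'\in I_2,\qquad w(z_i)=1,\quad w|_{T_{ij}}=0,\quad w(z_j)=0 .$$
Modulo $(x,y)$, the quadric $Q_{ij}$ expresses $v_iv_j$ as a combination of the $v_jv_k$ with $z_k\in\Sigma_1$ and $k\ne j$.

**(2.2) Lemma.** *(a) $\gamma\le\binom{n-\nu}2$.*

*(b) If $\gamma\le n-2$, the scheme defined by $I$ has embedding dimension at most one at each point of $\Gamma$.*

*(c) If $b\ge\gamma+2$ and $z\in\Sigma_2\setminus\{z_i,z_j\}$, then $Q_{ij}\in\mathfrak m_zI_z$.*

*Proof.* (a) The $Q_{ij}$ show that $G(-\Sigma)/PV$ is spanned by the squarefree monomials of $R_2$. So $c\le\binom{n-1-\nu}2$, and (2.1.1) applies.

(b) Here $\nu\ge1$. At $z_i\in\Sigma_2$ the $n-1$ quadrics $Q$ and $Q_{ij}$, $j\neq i$, have independent differentials.

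(c) Take a second relation $Q'=v_ju-xu'$ with $u(z)=1$ and $u=0$ on $T_{ij}\setminus\{z\}$. The quadric $\Delta:=wu'-uw'$ vanishes at the $d-n+1$ points of $\Gamma$ outside the base locus of the pencil, and also on $T_{ij}\setminus\{z\}$. These are $d-n+\nu-1\ge d-\gamma-2\ge h(2)$ points, so $\Delta\in I_2$. Finally, $uQ_{ij}=wQ'+x\Delta$, and $w$ and $x$ vanish at $z$. Q.E.D.

**(2.3) Proposition.** *Assume that $2\gamma+2\le\min(n,b)$, or that $n=2\gamma+1\ge3$ and $b\ge n+2$. Then the points of $\Gamma$ are not isolated in the zero set of $I$.*

*Proof.* Suppose that they are. For $z=z_i\in\Sigma_2$, the local ideal $I_z$ then needs at least $n$ generators. So there is a nonzero linear functional
$$o_z:I_z/\mathfrak m_zI_z\to\mathbb C$$
killing $Q$ and all the $Q_{ij}$, $j\ne i$. (Forms are dehomogenized by $v_i$.)

*Step 1. There is $F\in I_2$, congruent modulo $(x,y)$ to some $F'\in R_2$, with $o_z(F)\ne0$ for every $z\in\Sigma_2$.*

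By taking a general linear combination, it suffices to treat one point $z=z_i$. Start with any quadric of $I_2$ on which $o_z$ is nonzero. It contains no $v_j^2$. Remove the monomials $v_iv_j$ by means of the $Q_{ij}$. Then remove the remaining monomials $v_kv_j$ with $z_k\in\Sigma_2$ by means of the $Q_{kj}$, $k,j\ne i$. By (2.2.c), the value of $o_z$ does not change.

*Step 2.* Let $E\subseteq G\oplus G$ consist of the classes of the pairs of quadrics $(A,A')$ with $xA+yA'\in I$. Since $x$ and $y$ vanish on $\Sigma$, the map
$$o:E\to\mathbb C^{\Sigma_2},\qquad (A,A')\mapsto\big(o_z(xA+yA')\big)_z$$
is well defined. We claim that
$$\operatorname{rank}o\ge n-\gamma-1.\tag{2.3.1}$$

Put $W:=\langle v_i:z_i\in\Sigma_2\rangle$. Let $N$ be the kernel of the multiplication map $W\otimes R_1\to G(-\Sigma)/PV$, and let $M:=(W\otimes R)/RN$. Then $M_0=W$ and $\dim M_1\le c$. By (1.6), the kernel of $F'$ on $M_0$ has dimension at least $\nu-c=n-\gamma-1$.

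For $w$ in this kernel, $w\otimes F'\in R_1N$. Multiplying out gives an identity of polynomials
$$wF-\sum_{z_j\in\Sigma_1}v_jF_j=xA+yA',\qquad F_j\in I_2 .$$
These $v_j$ vanish on $\Sigma_2$. Therefore $o(A,A')=(w(z)\,o_z(F))_z$, and (2.3.1) follows.

*Step 3.* For every $v\in V$, the kernel of $o$ contains $(yv,-xv)$ and $(-w_0'v,w_0v)$. The first pairs form a space of dimension $n+1$ and vanish on $\Sigma$. The functions $w_0v$ restrict onto $\mathbb C^\Sigma$. So $\dim\ker o\ge2n$. Since $E$ lies in the kernel of $G\oplus G\to PG$,
$$\operatorname{rank}o\le2h(2)-\dim PG-2n.\tag{2.3.2}$$

The pencil $P$ separates the points of $\Gamma\setminus\Sigma$. Hence a subspace of $\mathbb C^{\Gamma\setminus\Sigma}$ which is stable under the ratio of two general members of $P$ is a coordinate subspace. By uniform position, it follows that
$$\dim PG\ge\min\big(d-n+1,\;h(2)+1\big).$$
Thus $\operatorname{rank}o\le\max(n+\gamma-b,\ \gamma)$. This contradicts (2.3.1) when $2\gamma+2\le\min(n,b)$.

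*Step 4.* Let $n=2\gamma+1\ge3$ and $b\ge n+2$. Then (2.3.1) and (2.3.2) force $\dim PG=h(2)+1$. So the annihilator of $PG$ in $\mathbb C^{\Gamma\setminus\Sigma}$ has dimension $b-n$. Choose in it $\varphi\ne0$ vanishing on a set $\Sigma_3$ of $b-n-1\ge1$ points. Then $\varphi P$ is the pencil $G^\perp(-\Sigma-\Sigma_3)$, which has no further base points.

Let $\Sigma'$ be obtained from $\Sigma$ by exchanging $z_1$ for a point of $\Sigma_3$. By symmetry, the same pencil equals $\varphi'V(-\Sigma')$ for some function $\varphi'$. So $P$ and $V(-\Sigma')$ define the same map to $\mathbb P^1$ on $h(2)+2$ points. Hence some basis $(w,w')$ of $V(-\Sigma')$ is a relation of $P$. The restriction $w|_\Sigma$ is nonzero and supported at $z_1$. By symmetry $\nu=n-1$, and (2.2.a) gives $\gamma=0$, a contradiction. Q.E.D.

**(2.4) Lemma.** *Let $C\subset\mathbb P^{n+1}$ be the birational image of a smooth curve by a complete linear series, with general hyperplane section $\Gamma$. Assume that $\gamma\le n-2$ and that some point of $\Gamma$ is not isolated in the zero set of $I$.*

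*Then $C$ lies on an integral surface $X$ of degree at most $n+\gamma$. The hyperplane section $Z$ of $X$ is the only component of the zero set of $I$ that meets $\Gamma$.*

*Proof.* Since the series is complete, every quadric through $\Gamma$ lifts to a quadric through $C$. By (2.2.b), the zero scheme of $I$ is a smooth curve near each point of $\Gamma$. Hence the intersection of the quadrics through $C$ has a component $X\supset C$ of dimension two. Its general section $Z$ is integral and nondegenerate, and $h_Z(2)=h(2)$. Now apply (1.5.2). Q.E.D.

The last lemma of this section is modelled on Ruzsa's triangle inequality.

**(2.5) Lemma.** *If $b_3>0$ and $b_3\ge\gamma_3+2$, then $\gamma_2\le\binom{2\gamma_3+1}2$.*

*Proof.* Choose $\Sigma_3$ disjoint from $\Sigma$, with $b_3-\gamma_3-2$ points. Then $B:=(V^3)^\perp(-\Sigma_3)$ has dimension $\gamma_3+2$. Since $VB\subseteq G^\perp(-\Sigma_3)$, uniform position gives
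$$\dim VB\le n+2\gamma_3+2,\qquad \dim PB\le2\gamma_3+3 .$$
The second inequality gives a pair $(\beta,\beta')\ne0$ in $B$ with $y\beta=x\beta'$. By the first, the pairs $(w,w')$ in $V$ with $\beta'w=\beta w'$ form a space of dimension at least $n-2\gamma_3$.

For such a pair, $yw-xw'$ vanishes wherever $(\beta,\beta')\neq0$. This happens at more than $h(3)$ points, so $(w,w')$ is a relation. Thus $n-\nu\le2\gamma_3+1$, and (2.2.a) applies. Q.E.D.

## 3. FINDING THE SURFACE.

Call an integral surface in $\mathbb P^r$ *small* if its degree $s$ satisfies $s\le(3n+3)/2$ and $d\ge3s/2$.

**(3.1) Proposition.** *A smooth, irreducible, nondegenerate, linearly normal curve $C\subset\mathbb P^r$ with $g>\pi(d,r)$ lies on a small surface.*

The proof occupies this section. Write $G_a$ for $G_a(d,r,s_0)$. Let $T$ be the largest $t$ with $b_t>0$. Since $g>G_3=b_1$, one has $T\ge2$.

### The case: $T\ge3$.

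Here $d>3n$. Assume that $C$ lies on no small surface. Put
$$\epsilon_t:=h(t)-(ts_0+1-\alpha),\qquad f:=2\gamma_2-3\alpha .$$
Then $\epsilon_1=0$, $\epsilon_2=\gamma_2-\alpha$ and $\epsilon_2+\epsilon_3=f+\gamma_3$. By (1.5.1),
$$\epsilon_{t+u}\ge\epsilon_t+\epsilon_u-\alpha\qquad(t+u\le T).\tag{3.1.1}$$

By (1.5.1) and (1.2), each of the following conditions contradicts $g>\pi(d,r)$.

(A) $\sum_{t\le T}\epsilon_t\ge0$. This gives $g\le G_{2T+1}$.

(B) $\sum_{t<T}\epsilon_t\ge0$ and $b_T\le\epsilon_T+\alpha+1$. This gives $g\le G_{2T}$, because $G_{2T}-G_{2T-1}=\lfloor(b_T+\epsilon_T+\alpha+1)/2\rfloor$.

By (3.1.1), condition (A) holds if $\epsilon_2\ge\alpha$. It also holds if $\epsilon_2\ge0$, $\epsilon_2+\epsilon_3\ge0$ and $\epsilon_4\ge\alpha$. In particular
$$\gamma_2\le2\alpha-1\le n-2 .$$

One has $b_2\ge n+b_3$. So (2.3) and (2.4) give $\gamma_2\ge\lfloor n/2\rfloor\ge\alpha$, that is, $\epsilon_2\ge0$.

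If $b_3\le\min(2,\gamma_3+1)$, then $T=3$ and (B) holds. So this is excluded, and in particular $b_2\ge n+2$. The second case of (2.3) now gives
$$2\gamma_2\ge n,\qquad f\ge n-3\alpha\ge-2 .$$

If $\gamma_3\le1$, then $b_3\ge\gamma_3+2$. Since $\gamma_2\geq3$, Lemma 2.5 forces $\gamma_2=3$, hence $n\le6$ and $f=0$. Therefore $\epsilon_2+\epsilon_3\ge0$ in all cases. By (A), $T\ge4$.

Put $\gamma':=h(4)-2h(2)+1\ge0$, so that $\epsilon_4=f+\gamma'$. Consider the second Veronese image of $\Gamma$ in its span $\mathbb P^{2n+\gamma_2}$. Its invariants $\gamma$ and $b$ are $\gamma'$ and $b_4$.

Suppose that $2\gamma'+2\le\min(2n+\gamma_2,b_4)$. By (2.3), the quartics through $\Gamma$ all contain a curve meeting $\Gamma$. This must be the curve $Z$ of (2.4), and $\deg Z\ge(3n+4)/2$ because $X$ is not small. Now $h_Z(t)=h(t)$ for $t\le4$, so (1.5.2) gives
$$\epsilon_4\ge3(n/2+2-\alpha)\ge\alpha ,$$
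and (A) holds. Therefore
$$2\gamma'+1\ge\min(2n+\gamma_2,\ b_4).$$

Three possibilities remain.

- If $T\ge6$, then $b_4\ge2n+1$. So $\gamma'\ge n$ and $\epsilon_4\ge2n-3\alpha\ge\alpha$. Condition (A) holds.
- If $T=5$, then $2\gamma'\ge n$. So $\epsilon_4+\epsilon_5\ge2\epsilon_4-\alpha\ge3n-7\alpha\ge0$. Condition (A) holds.
- If $T=4$ and $\gamma'\ge2$, then (A) holds. If $T=4$ and $\gamma'\le1$, then $b_4\le2\gamma'+1\le\epsilon_4+\alpha+1$, because $f+\alpha\ge n-2\alpha\ge1$. Condition (B) holds.

Each is a contradiction.

### The case: $T=2$.

Let $H:=\mathcal O_C(1)$. For the rest of this section put
$$b:=h^1(H),\qquad \gamma:=d-2r+1-b .$$
Then $b\le b_2$ and $\gamma_2\le\gamma$. Moreover
$$d=2n+1+\gamma+b,\qquad g=n+\gamma+2b,\qquad \deg(K_C-H)=3b+\gamma-3 .$$
The inequalities $g>G_4$ and $g>G_5$ say that
$$b\ge\gamma+2,\qquad n\ge3\gamma+1 .$$

If $\gamma\le3$, then $\Gamma$ lies on a curve of degree at most $n+\gamma_2$. For $\gamma_2=0,1$ these are the lemmas of Castelnuovo and of Fano and Eisenbud–Harris [E-H]. For $\gamma_2=2$, $n\ge5$ and for $\gamma_2=3$, $n\ge7$ it is proved in [Pk]. In each case the hypotheses are symmetric position and $d\ge2n+2\gamma_2+3$. By Bézout's theorem, (2.4) applies.

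If $\gamma\ge4$ and $b\ge2\gamma+2$, then (2.3) and (2.4) apply. In both situations the surface obtained is small. So assume
$$\gamma\ge4,\qquad\gamma+2\le b\le2\gamma+1 .$$
Let $H'$ be the moving part of $|K_C-H|$, and let $d'\le3b+\gamma-3\le4b-5$ be its degree.

*Suppose that $|H'|$ is not birational.* Then $H'=\phi^*M$ for a covering $\phi:C\to Y$ of degree $m\ge2$, with $h^0(M)=b$. Let $q$ be the genus of $Y$. Since $\deg M<2(b-1)$, the bundle $M$ is nonspecial. Hence $m(b-1+q)\le3b+\gamma-3$, and $m\le3$.

The line bundle $K_Y-M$ is a direct summand of $\phi_*(K_C-H')$ and has no sections. So $H^0(H)$ generates a subsheaf $E\subset\phi_*H$ of rank at most $m-1$. As $H$ is very ample, $m=3$ and $E$ has rank two; in particular $3q\le\gamma$. Since $h^0(E)=n+2$, Riemann–Roch gives $\deg E\le n+2q$. The image of $\mathbb P(E)$ is a small surface containing $C$.

*Suppose that $|H'|$ is birational.* Put $n':=b-2$, and let primes denote the invariants of a general hyperplane section of the image $C'\subset\mathbb P^{n'+1}$. Then $b_1'\le2b+\gamma-2$. Hence
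$$\sum_{t\ge2}b_t'\ge n+2,\qquad b_2'\le b+\gamma-\gamma_2'\le n .$$
So $b_3'>0$, and therefore $b_2'>n'$ and $b_3'\le\gamma+2-\gamma_2'$. If $\gamma_2'\ge2$, then $b_4'=0$, and
$$2\gamma_2'\le b+2\gamma-n\le b-\gamma-1\le(b-1)/2 .$$
As $n'\ge4$, in all cases $4\gamma_2'\le n'+1$. By (2.3) and (2.4), $C'$ lies on a surface of degree $s'<4n'/3$. Let $(S,H')$ be its desingularization. It falls under (i) or (ii) of (1.7).

We claim that $h^1(S,H')=0$. Otherwise $S$ is a scroll with $i>0$, so $d'\ge m(b-1)$ and $m\le3$. For $m=3$, the genus formula and $q\le s'-n'$ give
$$g\le2d'-2-3n'\le3b+2\gamma-2<g .$$
For $m\le2$ they give $g\le d'<g$. This proves the claim.

Blow up $S$ until it contains $C$, and put $L:=K_S+C-H'$. Since $H^1(K_S-H')=0$, the restriction map $H^0(S,L)\to H^0(C,K_C-H')$ is onto. Lifting the subspace $H^0(H)$ gives a rational map $S\dashrightarrow\mathbb P^r$ which extends the embedding of $C$. Its image $X$ is a surface, because $h^1(\mathcal O_S)<g$.

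If $p'$ is the sectional genus of $(S,H')$, then
$$L\cdot H'=d'+2p'-2-2s'\le d'-2n'-2\le b+\gamma-1 .$$
The Hodge index theorem, applied to the moving part of our linear system, gives
$$\deg X\le\frac{(b+\gamma-1)^2}{b-2}\le\frac{9\gamma}2+3 .$$
By convexity in $b$, it is enough to check the last inequality at $b=\gamma+2$ and $b=2\gamma+1$. Since $n\ge3\gamma+1$ and $d\ge8\gamma+5$, the surface $X$ is small.

This completes the proof of (3.1). Q.E.D.

## 4. DISCUSSION: Which genera occur?

**(4.1) Proposition.** *Let $C$ be as in (3.1), and let $s$ be the degree of a small surface containing it. Then $g\le\pi(d,r,s)$ and $s<4n/3$. Moreover $(d,g)\in\mathfrak S(r)\cup\mathfrak D(r)$, with this value of $s$ (respectively of $H^2$).*

*Proof.* Since $C$ is linearly normal and $d>s$, Lemma 1.7 applies, and $C$ lifts isomorphically to $S$. We first prove that $g\le\pi(d,r,s)$.

*Assume $p=s-n$.* The hyperplane section $Z$ is then smooth and projectively normal, because $s\ge2p+1$. So $b_t=h^1(Z,tH-\Gamma)$. Put $k:=\lfloor(d-1)/s\rfloor$. For $1\le t\le k$ one has $b_t=d-r-(t-1)s$. For $t>k+1$ one has $b_t=0$. By Clifford's theorem,
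$$b_{k+1}\le\max\big(0,\ \lfloor(d-(k+1)s)/2\rfloor+p\big).$$
Hence $g\le\max(G_{2k+1},G_{2k+2})$, evaluated at $(d,r,s)$.

*Assume that $S$ is a scroll.* Here $m\ge2$, because $q\le d-r<g$. Formula (1.3.1) reads
$$g=G_{2m-1}(d,r,s)+mq-(m-1)(s-n).$$
If $i=0$, then $s-n=2q$, so $g\le G_{2m-1}(d,r,s)$. If $i>0$, the inequality $d\ge m(n+i)$ gives $g\le G_{2m}(d,r,s)$.

*The remaining case does not occur.* In it, $s\ge s_0$ and $S$ is the conic bundle of (1.7.iii). With $a:=C\cdot f$, the Hodge index theorem gives
$$2g-2\le(a-1)d+(p-1)a-sa^2/4 .$$
Since $d+p-1\ge7s/4$, we may replace $a$ by $\max(a,4)$. Then $2g-2\le\Phi_a(d,r,s)\le\Phi_a(d,r,s_0)$. As $3s_0-4r+8\le6$, formula (1.2.1) gives $g\le\pi(d,r)$, a contradiction.

Thus $g\le\pi(d,r,s)$. Consequently $s<s_0$, that is, $s<4n/3$. So $S$ falls under (i) or (ii) of (1.7).

*Scrolls.* If $i>0$, then $d\ge me$ by (1.7). If moreover $e=s$, then $i=q$ and $\sigma$ is contracted to a point. Since $C$ is embedded, $d-ms=C\cdot\sigma\le1$.

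If $q=0$, then $E$ has a quotient of degree at most $\lfloor s/2\rfloor$, and again $d\ge me$.

Let $i=0$ and $q>0$, so that $n\ge7$. Suppose that $d<m\lceil s/2\rceil$. One has
$$g=1+m(q-1)+(m-1)(d-ms/2).$$
The Hurwitz formula gives $d\ge ms/2=m(n/2+q)$. So $s$ is odd, and
$$g\le mq+(m-1)(m-4)/2 .$$
For $m\le3$ this is at most $d-r$. For $m\ge4$ put $k:=\lceil m/4\rceil$. Using $s_0\le3n/2$, one gets
$$G_{2k+1}(d,r,s_0)\ge k\Big(mq-1+\frac{n(5m-13)}{16}\Big)\ge mq-1+\frac{7m(5m-13)}{64}\ge g .$$
Both contradict $g>\pi(d,r)$. Hence $(d,g)\in\mathfrak S(r)$.

*Rational surfaces.* Here $K^2\ge5$, so some member of $|-K|$ passes through a point of $C$. It does not contain $C$, because $-K\cdot H\le s+2<d$. Thus $K\cdot C<0$, and $\mathcal O_S(C)$ has no higher cohomology. The same holds for $H$.

The surface $S$ is the plane, or a Hirzebruch surface blown up at most three times. It therefore deforms to a del Pezzo surface. The two line bundles deform along with their sections. So we may assume that $S$ is del Pezzo, that $|H|$ is base point free, and that it embeds the smooth curve $C$.

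A $(-1)$-curve orthogonal to $H$ has intersection number at most one with $C$, so it can be contracted without changing $C$. After such contractions $H$ is ample. Hence $(d,g)\in\mathfrak D(r)$. Q.E.D.

**(4.2)** *The condition of Theorem 1.4 is necessary.* Let $g>\pi(d,r)$, and embed the curve in $\mathbb P^{r'}$, $r'\ge r$, by the complete hyperplane series. Then $g>\pi(d,r')$, so (3.1) and (4.1) apply in $\mathbb P^{r'}$. They give $g\le\pi(d,r',s)\le\pi(d,r,s)$, whence $s<4(r-1)/3$. The other conditions in (1.3) only become weaker when $r'$ is replaced by $r$.

We turn to existence. By general projection, it suffices to construct the curve in some $\mathbb P^{r'}$ with $r'\ge r$. If $g\le d-r$, a general line bundle of degree $d$ on any curve of genus $g$ does this. So assume from now on that $g>d-r$.

We use two facts about a del Pezzo surface (see [DR]). An ample class $H$ with $-K\cdot H\ge3$ is very ample. A nonzero nef class of positive arithmetic genus contains a smooth irreducible curve.

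**(4.3) Proposition.** *Every pair in $\mathfrak S(r)\cup\mathfrak D(r)$ occurs.*

*Proof.* For $\mathfrak D(r)$ this follows from the two facts above. The curve is nondegenerate because $d>H^2$.

For $\mathfrak S(r)$, choose a curve $Y$ of genus $q$ and a base point free line bundle $L$ of degree $s-e$, as follows.

- If $i\le0$, both are arbitrary; here $s-e\ge2q$.
- If $0<i<q$, take $Y$ hyperelliptic and $L=(q-i)g^1_2$.
- If $0<i=q$, take $L=\mathcal O_Y$.

Let $D$ and $D'$ be general effective divisors of degrees $d-me$ and $d-m(s-e)$. Then $D'\ne0$, since otherwise $g=m(q-1)+1\le d-r$. Choose a line bundle $M$ of degree $e$ with $m(M-L)\sim D'-D$. Since $e\ge2q+1$, it is very ample, and $h^0(L)+h^0(M)\ge r+1$.

On $\mathbb P(L\oplus M)$ write $H^0(H)=xH^0(M)\oplus yH^0(L)$, where $x,y$ are the fibre coordinates. Let $\delta,\delta'$ be equations of $D,D'$, and define
$$C:\quad \delta y^m=\delta'x^m .$$
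This curve is smooth. It is irreducible, being totally ramified over $D'$. It has degree $d$ and genus (1.3.1), and it is nondegenerate because $m\ge2$.

The system $|H|$ embeds the complement of $\sigma=\{x=0\}$, and it maps $\sigma$ by $|L|$ to a disjoint set. The curve $C$ meets $\sigma$ in $D$. The points of $D$ are separated by $|L|$; in the third case there is at most one. At these points $C$ is tangent to the fibres, which are embedded as lines. So $C$ is embedded. Q.E.D.

The last construction uses sums of squares in the manner of [G-P].

**(4.4) Proposition.** *Every $g\le\pi(d,r)$ occurs.*

*Proof.* For $s\ge s_0$ put $r_s:=\lfloor3s/4\rfloor+1$, so that $r_{s_0}=r$. Since $\pi(d,r_s,s)<0$ for large $s$, there is a largest $s$ with $g\le\pi(d,r_s,s)$. Fix it, and write $G_a,\Phi_a$ for the values at $(d,r_s,s)$. Put
$$p:=\lceil s/4\rceil=s+1-r_s\ge2,\qquad j:=4p+4-s=3s-4r_s+8\in\{4,5,6,7\}.$$

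Let $a$ be the least index with $g\le G_a$. Then $a\ge4$. The inequality $G_a>G_{a-1}$ gives
$$d-as/2\ge2-2p.\tag{4.4.1}$$
For even $a$ this is immediate. For $a=2m+1$ the inequality gives $d-ms\ge3$, and $s\le4p$.

We claim that there are integers $\xi_1,\dots,\xi_j$, of the same parity as $a$, with
$$\sum\xi_l^2=4(\Phi_a-2g+2)<a^2.\tag{4.4.2}$$
By the choice of $s$, we have $g>G_a(d,r_{s+1},s+1)$. If $a=2m+1$, this gives $0\le G_a-g<\binom{m+1}2$. The middle term of (4.4.2) is then $j+8(G_a-g)$, and we write $G_a-g$ as a sum of three triangular numbers. If $a$ is even, it gives $0\le\Phi_a-2g+2<a^2/4$, and we use the four squares theorem.

Put $m_l:=(a-\xi_l)/2$. We may assume that
$$b:=\tfrac12\Big(d-(p+1)a+\sum m_l\Big)$$
is an integer. For even $a$ this follows from (4.4.2). For odd $a$ it is achieved by choosing the sign of $\xi_1$.

Let $S$ be the del Pezzo surface obtained by blowing up $\mathbb P^1\times\mathbb P^1$ at $j$ general points. Denote its rulings by $\sigma,f$ and its exceptional curves by $E_l$. The class $H:=-K+(p-1)f$ is very ample, with $H^2=s$ and $h^0(H)=r_s+1$.

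The classes $e_l:=E_l-f/2$ have square $-1$. They are orthogonal to each other, to $H$ and to $f$. Put
$$C:=a\sigma+bf-\sum m_lE_l=\frac a2H+\frac{d-as/2}2f+\sum\frac{\xi_l}2e_l .$$
Then $C\cdot H=d$ and $C\cdot(C+K)=\Phi_a-\frac14\sum\xi_l^2=2g-2$.

It remains to show that $C$ is nef. Let $\Lambda$ be a $(-1)$-curve, and put $u:=\Lambda\cdot f$. If $u=0$, then $C\cdot\Lambda=(a\pm\xi_l)/2\ge0$ for some $l$. If $u\ge1$, the equations $\Lambda^2=K\cdot\Lambda=-1$ give
$$\sum(\Lambda\cdot e_l)^2=1+u-u^2K^2/4\le2 .$$
By (4.4.1), (4.4.2) and the Cauchy–Schwarz inequality,
$$2C\cdot\Lambda\ge a+(p-1)(a-2)u-a\sqrt2\ge2a-2-a\sqrt2>0 .$$

So $|C|$ contains a smooth irreducible curve. It is nondegenerate in $\mathbb P^{r_s}$, because $C\cdot f=a>H\cdot f$. Q.E.D.

The proof of Theorem 1.4 is now complete.

**(4.5) Example.** Let $r=10$ and $d=40$. Then $\pi(d,r)=54$. Above this value the class $\mathfrak S(10)$ contributes $55,56,57,60,61,63,66$, and $\mathfrak D(10)$ contributes nothing new. So the gaps below Castelnuovo's bound $66$ are exactly $58,59,62,64,65$.

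## 5. TWO OPEN QUESTIONS.

The curves of (4.4) are in general obtained by projection. This suggests the following questions.

**Question A.** *Which of the pairs in Theorem 1.4 are realized by linearly normal curves in $\mathbb P^r$?*

**Question B.** *Which of them are realized on a nonsingular quadric hypersurface of $\mathbb P^r$?*
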